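\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bN}{\mathbf N}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ab}{{\alpha\beta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
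\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Lee--Huang--Yang formula for dilute Bose mixtures\\ with general repulsive interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy density of a dilute three-dimensional mixture of Bose gases to second order, with the exact coefficient. The number of species and their masses are arbitrary. The pair potentials are radial and repulsive, may have hard cores, and need only have a finite first moment at infinity. No miscibility condition is imposed: the energy is the convex envelope of the sum of the mean-field and Lee--Huang--Yang terms. An example shows that finiteness of the scattering lengths alone does not suffice. The upper bound rests on an exact comparison between hard and soft potentials, which also extends the third order upper bound for a single species to hard spheres.
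\end{abstract}

\section{Introduction}

The components of a Bose mixture can share the available volume or separate, and the zero-point energy of the sound modes can decide between the two \cite{Larsen,Petrov,NP}. We compute the ground state energy at the order where this zero-point energy appears.

Consider $M\ge1$ species of bosons with masses $m_\alpha>0$, and put $\kappa_\alpha=(2m_\alpha)^{-1}$, $\kappa_\ab=\kappa_\alpha+\kappa_\beta$. Let $\bN=(N_1,\dots,N_M)$ be the particle numbers, $|\bN|$ their sum, and $\alpha_i$ the species of particle $i$. The Hamiltonian in the box $[0,L]^3$ is
\begin{equation}\label{H}
H_\bN=\sum_{i=1}^{|\bN|}-\kappa_{\alpha_i}\Delta_{x_i}+\sum_{i<j}v_{\alpha_i\alpha_j}(x_i-x_j),
\end{equation}
where the $v_\ab=v_{\beta\alpha}:\R^3\to[0,\infty]$ are measurable and radial. It is defined as a quadratic form on the $H^1$ functions of finite potential energy that are symmetric within each species. Dropping the symmetry does not change the ground state energy. We denote this energy by $E^{\rm D}_\bN(L)$ for Dirichlet and by $E^{\rm N}_\bN(L)$ for Neumann boundary conditions. Given densities $\rho\in[0,\infty)^M$ with sum $|\rho|$, we take $N_\alpha=\lfloor\rho_\alpha L^3\rfloor$ and let $e(\rho)$ stand for any number with
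\[
\liminf_{L\to\infty}L^{-3}E^{\rm N}_\bN(L)\le e(\rho)\le\limsup_{L\to\infty}L^{-3}E^{\rm D}_\bN(L).
\]
Our estimates therefore apply to the thermodynamic limit with either boundary condition.

For two species of mass $\frac12$ whose scattering lengths satisfy $a_{12}^2\le a_{11}a_{22}$, the prediction of \cite{Larsen,Petrov} is
\begin{multline}\label{larsen}
e(\rho)\simeq4\pi\big(a_{11}\rho_1^2+2a_{12}\rho_1\rho_2+a_{22}\rho_2^2\big)\\
+\frac{64\sqrt{2\pi}}{15}\sum_\pm\Big(a_{11}\rho_1+a_{22}\rho_2\pm\sqrt{(a_{11}\rho_1-a_{22}\rho_2)^2+4a_{12}^2\rho_1\rho_2}\Big)^{5/2}.
\end{multline}

For one species this is the formula of Lee, Huang and Yang (LHY) \cite{LHY}. Its first term was established in \cite{Dyson,LY}. The lower bound at second order is due to Fournais and Solovej \cite{FS,FS2}, and later proofs use Neumann boxes \cite{HHNST,FGJMOT}. The upper bound was obtained for weak coupling in \cite{ESY}, for sufficiently regular potentials in \cite{YY,BCS}, and recently for hard spheres and general potentials of finite range by Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS,BBCOS2}. An upper bound containing Wu's third order term \cite{Wu} is known for potentials in $L^2$ \cite{BOSS}. On the role of the symmetry and range assumptions for one species, see \cite{RT}.

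Mixtures were treated in the Gross--Pitaevskii and mean-field regimes in \cite{MNO}. The work closest to ours is that of Olivieri \cite{Oli}, on two miscible species of equal mass with integrable, non-increasing, compactly supported potentials. He proves that the first line of \eqref{larsen} is correct up to $O(|\rho|^{5/2})$. He obtains the second line under a softness hypothesis, which requires $\int v_\ab-8\pi a_\ab$ to vanish with the density and so excludes every fixed potential. He lists as open problems the removal of this hypothesis, the case of more species, and the case of hard cores.

We solve these three problems, and also remove the assumptions of equal masses, miscibility, monotonicity and compact support. The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:up} proves the upper bound. Its main step, which appears to be new, is an exact inequality: moving a potential outwards cannot lower the energy, provided the scattering length increases very slightly. This follows from a Schr\"odinger inequality for the pair density, in the spirit of \cite{HO}. For the resulting soft potentials a quasi-free state suffices, as in \cite{ESY,Oli}.
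\item Section \ref{sec:low} reduces the lower bound to Neumann boxes slightly larger than the healing length, following \cite{LY,HHNST,FGJMOT,Oli}.
\item Section \ref{sec:ren} eliminates the high momenta. We complete a square in the potential energy as in \cite{FS,FS2}, and one in the kinetic energy in a way related to \cite{Brooks,BBCO}. Mirror images are used as in \cite{HHNST}. We insert a cutoff in the first square. As a result we need neither an a priori condensation estimate nor a bound on $\int v_\ab$.
\item Section \ref{sec:bog} treats the remaining Hamiltonian with finitely many modes, using localization and Bogoliubov's method as in \cite{LS,LNSS}.
\item The appendices concern the Bogoliubov integral, the convex envelope, and a counterexample for slowly decaying potentials.
\end{itemize}

\subsection{Assumptions and notation}

\begin{definition}
Let $v=v_\ab$ be integrable outside some ball, and let $\kappa=\kappa_\ab$. The coupling constant $g=g_\ab$ and the scattering length $a=a_\ab$ are defined by
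\[
g=4\pi\kappa a=\inf\Big\{\int_{\R^3}\kappa|\nabla\varphi|^2+v\varphi^2\ :\ 1-\varphi\in\dot H^1(\R^3)\Big\}.
\]
\end{definition}

We use the following standard facts, see \cite[Appendix C]{LSSY}. For $v\in L^1$ the minimizer $\varphi$ is radial and non-decreasing, with values in $[0,1]$. The functions $\omega=1-\varphi$ and $G=v\varphi$ satisfy
\begin{equation}\label{scat}
-\kappa\Delta\omega=G,\qquad\int G=g,\qquad\omega(x)\le a/|x|.
\end{equation}
If $v\le v'$, then $\varphi\ge\varphi'$ and $g\le g'\le g+\int(v'-v)$. For bounded potentials $\varphi$ is positive and depends continuously on coupling constants, and $\frac{\mathrm d}{\mathrm dt}g(v+tU)=\int U\varphi_{v+tU}^2$. If $v$ is replaced by $\min(v,n)$, then the scattering lengths and the finite-volume energies increase to those of $v$ as $n\to\infty$, by compactness and Fatou's lemma.

\begin{assumption}\label{ass}
There are $C_0\ge1$ and lengths $0<\bar a\le R$ such that, with $Y=|\rho|\bar a^3$ and for all $\alpha,\beta$,
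\[
a_\ab\le\bar a\le C_0a_{\alpha\alpha},\qquad\int_{|x|>R}|x|\,v_\ab(x)\dd x\le C_0\bar aR,\qquad R\le C_0\bar a\,Y^{-1/1000}.
\]
\end{assumption}

Every fixed family with $a_{\alpha\alpha}>0$ and a finite first moment at infinity satisfies this at low density. The last condition also allows ranges that grow slowly as $\rho\to0$, as in \cite{Oli}. Unless stated otherwise, constants $C,c>0$ depend only on $M$, the masses and $C_0$.

For a real symmetric $M\times M$ matrix $B$, with positive and negative parts $B_\pm$, set
\[
I(B)=\frac1{20\pi^2}\int_0^\infty\Tr\,(D_sBD_s)_+^{5/2}\dd s,\qquad D_s=\diag\Big(\frac{2\kappa_\alpha}{\kappa_\alpha^2+s^2}\Big)^{1/2}.
\]
With $B(\rho)_\ab=\sqrt{\rho_\alpha\rho_\beta}\,g_\ab$ we define
\[
E_{\rm main}(\rho)=\frac12\sum_{\alpha,\beta}g_\ab\rho_\alpha\rho_\beta,\qquad E_{\rm LHY}(\rho)=I(B(\rho)),\qquad F=E_{\rm main}+E_{\rm LHY}.
\]
Let $F^{**}$ be the largest convex function below $F$ on $[0,\infty)^M$.

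\subsection{Main results}

\begin{theorem}\label{main}
Under Assumption \ref{ass} there is $C>0$ such that, for $Y\le C^{-1}$,
\[
-C(|\rho|\bar a)^{5/2}Y^{1/1000}\le e(\rho)-F^{**}(\rho)\le C(|\rho|\bar a)^{5/2}Y^{1/12}.
\]
\end{theorem}

\begin{proof}
By scaling we may take $\bar a=1$. We delete the species with $\rho_\alpha=0$. The upper bound is proved in Section \ref{sec:soft} and the lower bound in Section \ref{sec:low}.
\end{proof}

The envelope is explicit in the following two cases, which are proved in Appendix \ref{app:conv}.

\begin{corollary}\label{cor}
Let the hypotheses of Theorem \ref{main} hold.
\begin{itemize}
\item[(i)] If the matrix $(g_\ab)$ is positive semidefinite, then $F^{**}=F$. If moreover all masses are $\frac12$, then
\[
e(\rho)=4\pi\sum_{\alpha,\beta}a_\ab\rho_\alpha\rho_\beta+\frac{512\sqrt\pi}{15}\Tr\Big[\big(\sqrt{\rho_\alpha\rho_\beta}\,a_\ab\big)_{\alpha,\beta}\Big]^{5/2}+O\big((|\rho|\bar a)^{5/2}Y^{1/1000}\big).
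\]
For $M=2$ this is \eqref{larsen}.
\item[(ii)] For $M=2$ and fixed potentials with $g_{12}^2>g_{11}g_{22}$, put $s=\sqrt{g_{11}}\rho_1+\sqrt{g_{22}}\rho_2$. Then, with an error constant depending on the potentials,
\[
e(\rho)=\frac{s^2}2+\frac{2\sqrt2}{15\pi^2}\,s^{3/2}\sum_{\alpha=1}^2\kappa_\alpha^{-3/2}g_{\alpha\alpha}^{7/4}\rho_\alpha+O(|\rho|^{5/2+1/1000}).
\]
\end{itemize}
\end{corollary}

Theorem \ref{main} is uniform in the potentials. It thus also covers the window $g_{12}^2/(g_{11}g_{22})-1=O(Y^{1/2})$, where the two terms of $F$ compete and partially mixed phases are predicted \cite{NP}.

The comparison principle behind the upper bound is of independent interest.

\begin{theorem}\label{comp}
Let the $v_\ab$ be integrable outside some ball, with $a(v_\ab)\le\bar a$. Let $0<r<b$ and
\[
w_\ab=v_\ab\one_{\{|x|\ge r\}}+U_\ab,
\]
where $U_\ab=U_{\beta\alpha}\ge0$ is bounded, radial and supported in $\{r\le|x|\le b\}$. There is $C_*$, depending only on the masses, with the following property. If $C_*|\bN|\bar a^3\le L^3$,
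\[
\theta:=C_*b^2\big(\bar a|\bN|L^{-3}+L^{-2}\big)\le1,\qquad\text{and}\qquad a(w_\ab)\ge(1+\theta)\,a(v_\ab)\ \text{ for all }\alpha,\beta,
\]
then $E_\bN^{\rm D}(L)[v]\le E_\bN^{\rm D}(L)[w]$.
\end{theorem}

For one species and radial potentials it sharpens \cite{BBCOS,BBCOS2} by one order in the expansion.

\begin{corollary}\label{wu}
Let $M=1$ and $m_1=\frac12$. Let $v:\R^3\to[0,\infty]$ be radial and compactly supported, with scattering length $a>0$; hard spheres are allowed. There is $C$, depending on $v$, such that for small $\rho$
\begin{equation}\label{wueq}
e(\rho)\le4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho a^3\log(\rho a^3)+C\rho a^3\Big).
\end{equation}
\end{corollary}

Some decay beyond finiteness of the scattering lengths is necessary in Theorem \ref{main}.

\begin{proposition}\label{counter}
Let $M=2$, $m_1=m_2=\frac12$ and $0<\delta<\frac12$. Let $v_{11}=v_{22}=(1+|x|)^{-3-\delta}$, with scattering length $a$, and let $v_{12}$ be the hard core of radius $a$. Then there is $c_\delta>0$ such that for small $n$
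\[
e(n/2,n/2)\le4\pi an^2-c_\delta\,n^{2+\delta/(2-\delta)},\qquad\text{whereas}\qquad F^{**}(n/2,n/2)\ge4\pi an^2.
\]
\end{proposition}

\begin{remark}[What remains open]
For tails $|x|^{-p}$ the expansion holds if $p>4$ and can fail if $3<p<\frac72$. We do not settle the range $\frac72\le p\le4$. The error exponents in Theorem \ref{main} are not optimized, and we prove no lower bound matching \eqref{wueq}.
\end{remark}

\section{Upper bound}\label{sec:up}

In this section $E_\bN=E^{\rm D}_\bN(L)$, and $e_\alpha$ is the $\alpha$-th unit vector. Since the potentials are non-negative, $E_\bN$ is non-decreasing in each $N_\alpha$.

\subsection{Comparison of potentials}

We first bound the cost of adding a particle, using Dyson's nearest-neighbour construction \cite{Dyson}.

\begin{lemma}\label{insert}
If all scattering lengths are at most $2\bar a$ and $|\bN|\bar a^3\le cL^3$, then
\[
E_{\bN+e_\alpha}\le E_\bN+C\big(\bar a|\bN|L^{-3}+L^{-2}\big),
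\]
with constants depending only on the masses.
\end{lemma}

\begin{proof}
We may assume the potentials bounded. Let $\Psi$ be the ground state of $H_\bN$. Let $0\le\vartheta\le1$ vanish on the boundary of the box, equal $1$ on the central cube of side $L/2$, and satisfy $|\nabla\vartheta|\le C/L$. Put $j_i=\min(1,2\varphi_{\alpha\alpha_i})$ and $j=\vartheta(x)\min_ij_i(x-x_i)$. The eigenvalue equation gives
\[
\la j\Psi,(H_{\bN+e_\alpha}-E_\bN)j\Psi\ra=\int\Psi^2\Big(\kappa_\alpha|\nabla_xj|^2+\sum_i\kappa_{\alpha_i}|\nabla_{x_i}j|^2+\sum_iv_{\alpha\alpha_i}(x-x_i)j^2\Big).
\]
For fixed $(x_i)$, the $x$-integral of the bracket is at most $C(L+\bar a|\bN|)$. By \eqref{scat}, $j_i=1$ outside the ball of radius $4\bar a$. Hence $\int j^2\dd x\ge L^3/16$.
\end{proof}

\begin{lemma}\label{pair}
Let the potentials be bounded and integrable, and let $\Psi$ be the normalized ground state of $H_\bN$. Fix two particles, of species $\alpha$ and $\beta$. Let $u^2$ be the spherical average of the probability density of their relative position, and put $h=u^2/\varphi_\ab^2$. If $\lambda\ge E_\bN-E_{\bN-e_\alpha-e_\beta}$, then for every $s>0$
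\[
\Big(1-\frac{\lambda s^2}{3\kappa_\ab}\Big)\sup_{(0,s]}h\le h(s).
\]
\end{lemma}

\begin{proof}
Label the two particles $1,2$ and drop the indices $\alpha\beta$. Extend $\Psi$ by zero outside the box. Then $u\in H^1(\R^3)$, and $h$ is bounded because $\Psi$ is. Let $\chi$ be a radial Lipschitz function of $z=x_1-x_2$ with compact support. The eigenvalue equation gives
\[
\la\chi\Psi,(H_\bN-E_\bN)\chi\Psi\ra=\kappa\int|\nabla\chi|^2u^2 .
\]
On the left we drop the kinetic energy of the centre of mass of the pair and the interaction of the pair with the other particles. The energy of those other particles is at least $E_{\bN-e_\alpha-e_\beta}$. By the convexity inequality for gradients,
\[
\int\kappa|\nabla(\chi u)|^2+(v-\lambda)\chi^2u^2\le\kappa\int|\nabla\chi|^2u^2 .
\]
Insert $u=\varphi\sqrt h$. By the scattering equation,
\[
\int\kappa|\nabla(\chi u)|^2+v\chi^2u^2=\kappa\int\varphi^2|\nabla(\chi\sqrt h)|^2 .
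\]
Expanding the square and dropping $\chi^2|\nabla\sqrt h|^2$, we find
\[
\frac\kappa2\int\varphi^2\,\nabla(\chi^2)\cdot\nabla h\le\lambda\int\chi^2\varphi^2h .
\]
Now let $\chi$ tend to the indicator function of the ball of radius $t$. Since $\varphi$ is non-decreasing, for almost every $t$
\[
-\frac\kappa2t^2\varphi(t)^2h'(t)\le\lambda\int_0^t\varphi(t')^2h(t')\,t'^2\dd t'\le\frac\lambda3t^3\varphi(t)^2\sup_{(0,t]}h .
\]
Integrating from any $s'<s$ to $s$ gives $h(s')\le h(s)+\frac{\lambda s^2}{3\kappa}\sup_{(0,s]}h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Pairs with $v_\ab=0$ can be ignored. After replacing $v$ by $\min(v,n)$ with $n$ large, in $w$ as well, we may assume that $v$ is bounded and that $g(w)>(1+\theta/2)g(v)$. In particular $U\ne0$. For each pair of species put $v^{\rm in}=v\one_{\{|x|<r\}}$ and
\[
v_t=v-tv^{\rm in}+s(t)U,\qquad s(0)=0,\qquad\dot s\int U\varphi_t^2=\Big(1+\frac\theta2\Big)\int v^{\rm in}\varphi_t^2,
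\]
where $\varphi_t$ is the scattering solution of $v_t$. Since $v_t\ge v-tv^{\rm in}$, we have
\[
\frac{\mathrm d}{\mathrm dt}g(v_t)=\frac\theta2\int v^{\rm in}\varphi_t^2\le-\frac\theta2\,\frac{\mathrm d}{\mathrm dt}g(v-tv^{\rm in}).
\]
Thus $g(v_t)\le(1+\theta/2)g(v)<g(w)$. This forces $s(t)<1$. The differential equation therefore has a solution on $[0,1]$, and $v_1\le w$.

Apply Lemma \ref{insert} twice to the potentials $v_t$, and then Lemma \ref{pair}. For $C_*$ large, every pair of particles satisfies
\[
\sup_{(0,r]}h\le(1-\theta/4)^{-1}\inf_{[r,b]}h\le(1+\theta/2)\inf_{[r,b]}h .
\]
By the Feynman--Hellmann formula, $\frac{\mathrm d}{\mathrm dt}E_\bN[v_t]$ is the sum over all pairs of
\[
\int(\dot sU-v^{\rm in})\varphi_t^2h\ge\Big((1+\theta/2)\inf_{[r,b]}h-\sup_{(0,r]}h\Big)\int v^{\rm in}\varphi_t^2\ge0 .
\]
Hence $E_\bN[v]\le E_\bN[v_1]\le E_\bN[w]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wu}]
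By \cite[Theorem 1]{BOSS}, \eqref{wueq} holds with Dirichlet boundary conditions for every non-negative, radial, compactly supported potential in $L^2(\R^3)$ with scattering length $a>0$. Fix such a potential $U$, bounded and supported in a shell outside the support of $v$. The function $t\mapsto a(tU)$ has positive derivative at $t=1$. So for a suitable $C$ and large $L$, Theorem \ref{comp} applies with $w=(1+C\rho)U$. It gives $E_\bN[v]\le E_\bN[w]\le(1+C\rho)E_\bN[U]$.
\end{proof}

\subsection{The trial state for soft potentials}\label{sec:soft}

Let $\bar a=1$, and let $\mu=C|\rho|$ be as in Lemma \ref{env}. Put $b=\mu^{-1/6}$ and $r=b/2\ge R$. Choose $U_\ab$ constant on the shell $\{r\le|x|\le b\}$, such that
\[
a(w_\ab)=(1+C\mu^{2/3})\,a_\ab .
\]
This is possible: as the constant runs from $0$ to $\infty$, $a(w_\ab)$ grows continuously from at most $a_\ab$ to at least $b$. By Theorem \ref{comp} it suffices to bound the energy of $w$.

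In this subsection $\varphi,\omega,G$ refer to $w$, while $g$, $B(\cdot)$ and $F$ still refer to $v$. By \eqref{scat} and Assumption \ref{ass},
\begin{equation}\label{soft}
\omega\le C/b\ \text{ on }\operatorname{supp}w,\qquad\int w\le C,\qquad|\widehat G(k)-g|\le C(\mu^{2/3}+b|k|).
\end{equation}

Let $\eps(k)=k^2\diag(\kappa_\alpha)$. A translation invariant quasi-free state is described by real symmetric matrices $\gamma(k)\ge0$ and $\xi(k)$, with inverse Fourier transforms $\check\gamma,\check\xi$, and by condensate densities $\sigma_\alpha^0\geq0$. Its total densities are $\sigma_\alpha=\sigma^0_\alpha+\check\gamma_{\alpha\alpha}(0)$. By Wick's rule its energy density is
\[
\mathcal F=\int\Tr(\eps\gamma)\frac{\dd k}{(2\pi)^3}+\frac12\sum_{\alpha,\beta}\int w_\ab\Big(\sigma_\alpha\sigma_\beta+2\sqrt{\sigma^0_\alpha\sigma^0_\beta}\,(\check\gamma_\ab+\check\xi_\ab)+\check\gamma_\ab^2+\check\xi_\ab^2\Big).
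\]

\begin{lemma}\label{qf}
Let $|\sigma|\le C\mu$ and $B(\sigma)\ge-C\mu^{7/6}$. There are $\sigma^0\ge0$ and commuting radial $\gamma,\xi\in L^2\cap L^\infty$, with $\gamma\ge0$, $\xi^2=\gamma(1+\gamma)$ and $\check\gamma,\check\xi$ bounded, such that the total densities are $\sigma$ and $\mathcal F\le F(\sigma)+C\mu^{31/12}$.
\end{lemma}

\begin{proof}
Let $B_k$ have entries $\sqrt{\sigma_\alpha\sigma_\beta}\,\widehat G_\ab(k)$, and let $k_0=C\mu^{7/12}$ with $C$ large. By \eqref{soft}, $\eps+2B_k\ge\eps/2$ for $|k|\ge k_0$. For these $k$ let $\mathsf E$ and $S$ be the matrices \eqref{ES} associated with $B_k$. Then $S\ge2^{-1/2}$, by operator monotonicity of the square root. With $Z=S-1$ we choose
\[
\gamma=\tfrac14ZS^{-1}Z,\qquad\xi=\tfrac14(S^{-1}-S)=\gamma-\tfrac12Z ,
\]
and we put $\gamma=\xi=0$ for $|k|<k_0$. Since $S\eps S=\eps+2B_k$,
\begin{equation}\label{trace}
\Tr\big(\eps\gamma+B_k(\gamma+\xi)\big)=\tfrac12\Tr(\mathsf E-\eps-B_k)\qquad(|k|\ge k_0).
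\end{equation}

The identity $(\mathsf E+\eps_{\alpha\alpha})(\mathsf E-\eps)e_\alpha=2\eps^{1/2}B_k\eps^{1/2}e_\alpha$ gives $|Ze_\alpha|\le C|B_ke_\alpha|/k^2$. Therefore $\gamma_{\alpha\alpha}\le C\mu\sigma_\alpha/k^4$ and $\check\gamma_{\alpha\alpha}(0)\le C\mu^{5/12}\sigma_\alpha$. We may thus define $\sigma^0_\alpha=\sigma_\alpha-\check\gamma_{\alpha\alpha}(0)\ge0$. The kinetic energy is finite because $\int\widehat G^2/k^2<\infty$.

From $Z\eps+\eps Z=2B_k-Z\eps Z$ we get
\[
\xi_\ab=-\frac{(B_k)_\ab}{\kappa_\ab k^2}+O(\mu^2/k^4)\qquad(|k|\ge k_0).
\]
Fix $\alpha,\beta$, and put $s=\sqrt{\sigma_\alpha\sigma_\beta}$ and $\tilde\xi=\check\xi+s\omega$. Since $\widehat\omega=\widehat G/(\kappa_\ab k^2)$, the preceding bounds give
\[
\|\check\gamma\|_\infty+\|\tilde\xi\|_\infty+\Big|s-\sqrt{\sigma_\alpha^0\sigma_\beta^0}\Big|\le C\mu^{17/12}.
\]
We now use the identities
\[
w(s^2+2s\check\xi+\check\xi^2)=s^2G(1+\omega)+2sG\check\xi+w\tilde\xi^2,\qquad w\check\gamma=G\check\gamma+w\omega\check\gamma .
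\]
Together with \eqref{soft}, \eqref{trace} and Plancherel's formula they yield
\[
\mathcal F=E_{\rm main}(\sigma)+\int_{|k|\ge k_0}f(k,B_k)\frac{\dd k}{(2\pi)^3}+O\big(\mu^{8/3}+\mu^{29/12}b^{-1}+\mu^{17/6}+\mu^2k_0\big),
\]
with $f$ as in \eqref{f}. The error is $O(\mu^{31/12})$. For $|k|\le\mu^{1/3}$ we have $B_k\le B(\sigma)+C\mu^{7/6}$, and for larger $k$ we have $f\le C\mu^3/k^4$. By Lemma \ref{integral}, the integral is at most $I(B(\sigma))+C\mu^{8/3}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Lemma \ref{env} provides weights $\lambda_j$ and densities $\sigma^j$ with $\rho=\sum\lambda_j\sigma^j$ and $F^{**}(\rho)=\sum\lambda_jF(\sigma^j)$. Lemma \ref{qf} applies to each $\sigma^j$.

Cut the box into slabs of volumes $\lambda_jL^3$. Let $0\le\vartheta_j\le1$ be smooth, supported in the $j$-th slab and equal to $1$ at distance $1$ from its boundary, with $|\nabla\vartheta_j|\le C$. Put $\gamma=\sum\vartheta_j\gamma^j\vartheta_j$ and $\xi=\sum\vartheta_j\xi^j\vartheta_j$. Then $\gamma$ is trace class and $\left(\begin{smallmatrix}\gamma&\xi\\\xi&1+\gamma\end{smallmatrix}\right)\ge0$. Every such pair belongs to a quasi-free state, possibly mixed, on the Fock space (see e.g.\ \cite{Nam}). We displace this state by the condensate $\sum_j\vartheta_j(\sigma_\alpha^{0,j})^{1/2}$.

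The resulting state satisfies Dirichlet conditions. Since $w$ is integrable and the kernels are bounded, its energy is $L^3\sum\lambda_j\mathcal F_j+o(L^3)$. The number of particles of species $\alpha$ has mean $\rho_\alpha L^3+o(L^3)$ and variance $O(L^3)$. So with probability $1-o(1)$ there are at least $N'_\alpha=N_\alpha-o(L^3)$ particles of each species. By monotonicity in the particle numbers,
\[
E_{\bN'}[w]\le L^3\big(F^{**}(\rho)+C\mu^{31/12}\big)+o(L^3).
\]
Lemma \ref{insert} restores the missing particles at a cost $o(L^3)$.
\end{proof}

\section{Lower bound}\label{sec:low}

In Sections \ref{sec:low}--\ref{sec:bog} we keep $\bar a=1$ and $\mu=C|\rho|$. We work in the box $\Lambda=[0,\ell]^3$, where
\[
\ell=K\mu^{-1/2},\qquad\mu^{-1/500}\le K\le2\mu^{-1/500}.
\]
Then
\begin{equation}\label{scales}
\mu=K^2\ell^{-2},\qquad\ell\ge cK^{251},\qquad\log\ell\le C\log K,\qquad R\le CK^{1/2}.
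\end{equation}
The LHY energy of the box is of order $K^5\ell^{-2}$, and we allow errors of order
\[
\cE=K^{9/2}\ell^{-2}=\ell^3\mu^{5/2}K^{-1/2}.
\]
For chemical potentials $\nu\in\R^M$, let $\Omega(\nu)=\min_{\sigma\in[0,\infty)^M}(F(\sigma)-\nu\cdot\sigma)$.

\begin{theorem}\label{box}
If $\mu$ is small and $\nu_\alpha\le\mu$ for all $\alpha$, then for every $\bN$
\begin{equation}\label{boxeq}
E_\bN^{\rm N}(\ell)-\nu\cdot\bN\ge\ell^3\Omega(\nu)-C\cE .
\end{equation}
\end{theorem}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Take $\nu$ from Lemma \ref{env}, and choose $K$ so that $L/\ell$ is an integer. Divide the large box into cubes of side $\ell$, impose Neumann conditions on them, and drop the interactions between different cubes. Theorem \ref{box} gives
\[
E^{\rm N}_\bN(L)\ge\nu\cdot\bN+L^3\big(\Omega(\nu)-C\mu^{5/2}K^{-1/2}\big).
\]
Finally, $\nu\cdot\rho+\Omega(\nu)=F^{**}(\rho)$.
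\end{proof}

We make two reductions in the proof of Theorem \ref{box}.

First, it suffices to prove \eqref{boxeq} for $\nu_\alpha\le3\mu$ and $|\bN|\le\bar N:=\lceil A\mu\ell^3\rceil$, for each fixed $A\ge1$ and with $C$ depending on $A$. Indeed, take all $\nu_\alpha=3\mu$. Then $\Omega(\nu)\ge-C\mu^2$ with $C$ independent of $A$. So for $A$ large, $E^{\rm N}_\bN(\ell)\ge2\mu\bar N$ whenever $|\bN|=\bar N$. Splitting a larger system into groups of $\bar N$ particles gives $E^{\rm N}_\bN(\ell)\ge\mu|\bN|$ for $|\bN|>\bar N$. This implies \eqref{boxeq} for such $\bN$, since $\Omega\le0$.

Second, we replace $v$ by $\min(v,n)\one_{\{|x|\le\ell\}}$, which lowers the energy. For $n$ large this changes $g$ by $O(R/\ell)$. By \eqref{lip} and \eqref{qstar} it changes $\ell^3\Omega$ by $O(\mu^2R\ell^2)=O(\cE)$. From now on $v$ is bounded and vanishes for $|x|>\ell$. No estimate will depend on $n$.

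We have $\int|x|G\le CR$. The set of $x\in\Lambda$ with $x-z\notin\Lambda$ has volume at most $C|z|\ell^2$. Hence, for Lipschitz functions $\phi$ on $\Lambda^2$,
\begin{equation}\label{contact}
\int_\Lambda\Big|\int_\Lambda G(x-y)\phi(x,y)\dd y-g\,\phi(x,x)\Big|\dd x\le CR\ell^2\big(\|\phi\|_\infty+\ell\|\nabla\phi\|_\infty\big).
\end{equation}

\paragraph{Parameters.} With a large constant $A'\ge1$, fixed in Section \ref{sec:ren}, we set
\[
J=K^8,\qquad p_c=J/\ell,\qquad T_1=J^4\ell^{-3/2},\qquad T_*=12\mu\bar N,\qquad\tau=A'T_*^2 .
\]
Up to constants, $\bar N\simeq K^2\ell$, $T_*\simeq K^4\ell^{-1}$ and $\tau\simeq J\ell^{-2}$. In particular $\mu\ll\tau\ll p_c^2$ and $T_1\le T_*/J$.

\paragraph{Second quantization.} We work in the bosonic Fock space over $\mathfrak h=L^2(\Lambda)\otimes\mathbb C^M$, restricted to at most $\bar N$ particles. The variables $x,y$ include the species label, and $\int\mathrm dx$ includes the sum over it.

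Let $t=-\kappa_\alpha\Delta$ with Neumann conditions. Its real eigenfunctions $u_p$ are labelled by $p=(k,\alpha)$ with $k\in\frac\pi\ell\mathbb N_0^3$. We write $|p|=|k|$ and denote the eigenvalues by $t_p=\kappa_\alpha k^2$. We have $|u_p|\le C\ell^{-3/2}$ and $|\nabla u_p|\le C|p|\ell^{-3/2}$.

Call $p$ \emph{low} if $|p|\le p_c$. There are $O(J^3)$ low modes. Let $P$ project onto them, let $Q=1-P$, and let $\cP_+=\{k\in\frac\pi\ell\mathbb N_0^3:0<|k|\le p_c\}$. We use the operators
\[
T=\sum_{p\text{ low}}t_pa_p^*a_p,\qquad n_H=\mathrm d\Gamma(Q),\qquad\psi_x=\sum_{p\text{ low}}u_p(x)a_p=z_x+\phi_x .
\]
Here $z_x$ contains the terms with $k=0$ and $\phi_x$ those with $k\in\cP_+$. Let $\bn=(n_\alpha)$ be the numbers of low particles of each species. Let $n_+\le C\ell^2T$ be the number of particles with momentum in $\cP_+$.

For a two-body operator $\cD$ that is symmetric under exchange, let
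\[
V[\cD]=\sum_{i<j}(P_iP_j\cD_{ij}P_iP_j),\qquad\cD^0_\ab=\la u_{0\alpha}\otimes u_{0\beta},\cD\,u_{0\alpha}\otimes u_{0\beta}\ra .
\]
All such operators below preserve the species of each particle. We write $G$ also for multiplication by $G_\ab(x-y)$.

Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\frac12]$ and to $\frac\pi2$ on $[1,\infty)$. Put
\[
\chi_1=\cos\vartheta(T/T_1),\quad\chi_2=\sin\vartheta(T/T_1)\cos\vartheta(T/T_*),\quad\chi_3=\sin\vartheta(T/T_*),\quad\chi=1-\chi_3 .
\]
Then $\chi_1^2+\chi_2^2+\chi_3^2=1$. Theorem \ref{box} follows from the next two propositions.

\begin{proposition}\label{eff}
There is a self-adjoint $\cD$ on $P\mathfrak h\otimes P\mathfrak h$ with
\begin{equation}\label{Dbounds}
\|\cD\|\le CJ^7\ell^{-4},\qquad\cD^0_\ab\le C\ell^{-4}\log\ell-\ell^{-6}\sum_{k\in\cP_+}\frac{g_\ab^2}{\kappa_\ab k^2},
\end{equation}
such that $H_\bN-\nu\cdot\bN\ge H_{\rm eff}$, where
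\[
H_{\rm eff}=T-\nu\cdot\bn+V[G]-\chi_3V[G]\chi_3-\chi\Big(V[\cD]+\frac{T^2}{4T_*}+\frac TJ+\ell^{-2}\Big)\chi .
\]
\end{proposition}

\begin{proposition}\label{effbound}
$H_{\rm eff}\ge\ell^3\Omega(\nu)-C\cE$.
\end{proposition}

\section{Renormalization of the potential energy}\label{sec:ren}

In this section we prove Proposition \ref{eff}. Let $\Psi$ be in the form domain and put
\[
\Phi=\chi\Psi,\qquad\Psi_2(x,y)=a_xa_y\Psi,\qquad\Theta(x,y)=\psi_x\psi_y\Phi .
\]
The last two are symmetric functions with values in the Fock space. The potential energy equals $\frac12\la\Psi_2,v\Psi_2\ra$. Expanding $v\|\Psi_2-\varphi\Theta\|^2\ge0$, we obtain
\begin{align}
\tfrac12\la\Psi_2,v\Psi_2\ra\ge{}&2\Re\la\Phi,V[G]\Psi\ra-\tfrac12\la\Theta,G\varphi\,\Theta\ra\notag\\
&+\Re\la G\Theta,(Q\otimes Q)\Psi_2\ra+2\Re\la G\Theta,(Q\otimes P)\Psi_2\ra .\label{split}
\end{align}

The vector $\Phi$ lies in the spectral subspace $\{T\le T_*\}$, which is invariant under all annihilation operators and under $n_H$. Since $\sum_{k\in\cP_+}k^{-2}\le C\ell^2J$, every $\Xi$ in this subspace satisfies, by Cauchy--Schwarz,
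\begin{equation}\label{l1}
\sum_{0<|p|\le p_c}\|a_p\Xi\|\le C\ell J^{1/2}\|T^{1/2}\Xi\|,\qquad\sum_{p\text{ low}}\|a_p\Xi\|\le CW\|\Xi\|,\qquad W^2:=\ell^2JT_* .
\end{equation}
For the second bound we used $\bar N\le W^2$. These bounds can be iterated.

Put $t'=(t-\tau)Q\ge tQ/2$ and $\mathcal A=(Q\otimes Q)(t_1+t_2-2\tau)^{-1}$.

\begin{lemma}\label{QQ}
With $C$ independent of $A'$,
\[
\la\mathrm d\Gamma(t')\ra_\Psi+\Re\la G\Theta,(Q\otimes Q)\Psi_2\ra\ge-\tfrac12\la G\Theta,\mathcal AG\Theta\ra-CT_*^2\la n_H\ra_\Psi .
\]
\end{lemma}

\begin{proof}
Let $\zeta=(t_1')^{1/2}\mathcal AG\Theta$. By symmetry in $x$ and $y$, we have $\|\zeta\|^2=\frac12\la G\Theta,\mathcal AG\Theta\ra$ and
\[
\Re\la G\Theta,(Q\otimes Q)\Psi_2\ra=2\Re\int\Big\la\int a_y^*\zeta(x,y)\dd y,\ (t'^{1/2}a)_x\Psi\Big\ra\dd x .
\]
Completing the square, the left side in the lemma is at least $-\int\|\int a_y^*\zeta(x,y)\dd y\|^2\dd x$.

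Write $\zeta=\sum_{p,q\text{ low}}\zeta_{pq}(x,y)\,a_pa_q\Phi$. Viewed as an integral operator on $\mathfrak h$, the real kernel $\zeta_{pq}$ is
\[
\zeta_{pq}=\int_0^\infty t'^{1/2}e^{-st'}Q\,G_{pq}\,Qe^{-st'}\dd s,\qquad G_{pq}(x,y)=G(x-y)u_p(x)u_q(y).
\]
Young's inequality gives $\|G_{pq}\|\le C\ell^{-3}$. Hence
\[
\|\zeta_{pq}\|\le C\ell^{-3}\int_0^\infty s^{-1/2}e^{-csp_c^2}\dd s\le C\ell^{-3}p_c^{-1}.
\]
By the commutation relations, $\int\|\int a_y^*\zeta\dd y\|^2\dd x$ equals $\|\zeta\|^2$ plus
\[
\sum_{p,q,p',q'}\int\big\la a(\zeta_{p'q'}(x,\cdot))\,a_pa_q\Phi,\ a(\zeta_{pq}(x,\cdot))\,a_{p'}a_{q'}\Phi\big\ra\dd x .
\]
Since $\zeta_{pq}=\zeta_{pq}Q$, we have $\int\|a(\zeta_{pq}(x,\cdot))\Xi\|^2\dd x\le\|\zeta_{pq}\|^2\|n_H^{1/2}\Xi\|^2$. By \eqref{l1}, the sum is therefore at most
\[
C\ell^{-6}p_c^{-2}\Big(\sum_{p,q}\|a_pa_qn_H^{1/2}\Phi\|\Big)^2\le C\ell^{-6}p_c^{-2}W^4\la n_H\ra_\Phi\le CT_*^2\la n_H\ra_\Psi .\qedhere
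\]
\end{proof}

\begin{lemma}\label{QP}
For $A'$ large,
\[
2\Re\la G\Theta,(Q\otimes P)\Psi_2\ra\ge-\frac\tau3\la n_H\ra_\Psi-\Big\la\frac{T^2}{4T_*}+\frac TJ+\ell^{-2}\Big\ra_\Phi .
\]
\end{lemma}

\begin{proof}
Let $X(x)=\int G(x-y)\psi_y^*\psi_y\psi_x\dd y$. The left side equals $2\Re\int\la X(x)\Phi,(Qa)_x\Psi\ra\dd x$, which is at least $-\frac\tau3\la n_H\ra_\Psi-\frac3\tau\|QX\Phi\|^2$. Here $Q$ acts on the variable $x$. We split $X=X_0+X_1$, where $X_0$ is obtained by replacing $G_\ab$ by $g_\ab\delta$.

\emph{The term $X_0$.} Insert $\psi=z+\phi$. The terms with at most one factor $\phi$ are annihilated by $Q$. For the others we use $Q\le-p_c^{-2}\Delta$. Their gradients are sums of products of three factors $\nabla\phi_x$, $\phi_x$ and $c_x\in\{z_x,\phi_x\}$, with various species labels. The leftmost factor appears as an adjoint and the other two do not.

We remove the adjoint by $\|d^*\Xi\|^2=\|d\Xi\|^2+[d,d^*]\|\Xi\|^2$. The commutator is at most $Cp_c^3$ for $z_x$ and $\phi_x$, and at most $Cp_c^5$ for $\nabla\phi_x$. By \eqref{l1},
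\[
\|\phi_x\Xi\|^2\le Cp_c\la T\ra_\Xi,\qquad\|c_x\Xi\|^2+\|c_x^*\Xi\|^2\le Cp_cT_*\|\Xi\|^2 .
\]
Consequently
\begin{align*}
\|QX_0\Phi\|^2&\le Cp_c^{-1}T_*\int\Big(\|\phi_x\nabla\phi_x\Phi\|^2+p_c^3\|\nabla\phi_x\Phi\|^2+p_c^5\|\phi_x\Phi\|^2\Big)\dd x\\
&\le CT_*\la T^2+J^4\ell^{-2}T\ra_\Phi ,
\end{align*}
where we used $\sum_{p\text{ low}}|p|^2a_p^*Ta_p\le CT^2$. For $A'$ large this gives
\[
\frac6\tau\|QX_0\Phi\|^2\le\Big\la\frac{T^2}{4T_*}+CJ^4\ell^{-1}T\Big\ra_\Phi .
\]

\emph{The term $X_1$.} Write $X_1=\sum_{p,q,r\text{ low}}f_{pqr}(x)\,a_r^*a_qa_p$, with
\[
f_{pqr}(x)=u_p(x)\int\big(G(x-y)-g\,\delta(x-y)\big)u_q(y)u_r(y)\dd y .
\]
The integral is $O(\ell^{-3})$ pointwise, and \eqref{contact} bounds its $L^1$ norm. So $\|f_{pqr}\|_2^2\le CRJ\ell^{-7}$, and the factor $J$ is absent when all three momenta vanish. Using $\|a_r^*\Xi\|\le\|a_r\Xi\|+\|\Xi\|$ and \eqref{l1}, we find
\[
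\|X_1\Phi\|^2\le CR\ell^{-7}\big\la\bar N^3+JW^4(\ell^2JT+J^6)\big\ra_\Phi .
\]
Since $W^4\le\ell^4J^2\tau$,
\[
\frac6\tau\|X_1\Phi\|^2\le CR\,\big\la K^{-2}\ell^{-2}+J^4\ell^{-1}T+J^9\ell^{-3}\big\ra_\Phi .
\]
The lemma now follows from \eqref{scales}.
\end{proof}

\begin{lemma}\label{two}
There is $\cD$ satisfying \eqref{Dbounds} such that $G\varphi+G\mathcal AG\le G+\cD$ as forms on $P\mathfrak h\otimes P\mathfrak h$.
\end{lemma}

\begin{proof}
We fix a pair of species and suppress the labels. Let $\mathcal G=(t_1+t_2+\ell^{-2})^{-1}$ on $L^2(\Lambda^2)$, and let $\mathcal R=\mathcal A-\mathcal G$.

\emph{The term $G\mathcal GG$.} The kernel of $\mathcal G$ is positive. By Schur's test, $G\mathcal GG$ is bounded above by multiplication with $G\cdot(\mathcal GG)$, where $\mathcal GG$ means $\mathcal G$ applied to the function $G(x-y)$.

Let $\omega_\ell=(\ell^{-2}-\kappa_\ab\Delta)^{-1}G$ on $\R^3$. Then $0\le\omega_\ell\le\omega\le C/(1+|x|)$, and $\omega_\ell\le C\ell^{-1}e^{-c|x|/\ell}$ for $|x|\ge2\ell$. Let $\pi$ run over the group generated by the reflections in the faces of $\Lambda$. Since $\omega_\ell$ is radial, $\sum_\pi\omega_\ell(x-\pi y)$ satisfies Neumann conditions in both variables, and
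\[
(t_1+t_2+\ell^{-2})\sum_\pi\omega_\ell(x-\pi y)=\sum_\pi G(x-\pi y)\ge G(x-y).
\]
Hence $\mathcal GG\le\omega(x-y)+\omega^{\rm im}(x,y)$, where
\[
\omega^{\rm im}(x,y)=\sum_{\pi\ne\mathrm{id}}\omega_\ell(x-\pi y)\le\frac C{1+\operatorname{dist}(x,\partial\Lambda)},\qquad\iint_{\Lambda^2}G\,\omega^{\rm im}\le C\ell^2\log\ell .
\]
As $\varphi+\omega=1$, the inequality of the lemma holds with $\cD$ the compression of $G\omega^{\rm im}+G\mathcal RG$.

\emph{The term $G\mathcal RG$.} The operator $\mathcal R$ is diagonal in the basis $u_p\otimes u_q$. Put $m=\min(|p|,|q|)$. If $m\le p_c$, the eigenvalue is $-(t_p+t_q+\ell^{-2})^{-1}$. Otherwise it lies in $[0,C\tau m^{-4}]$.

For a bounded function $\phi$ on $\Lambda^2$ let $c_{pq}=\la u_p\otimes u_q,G\phi\ra$. The function $x\mapsto\int G(x-y)\phi(x,y)u_q(y)\dd y$ is bounded by $C\ell^{-3/2}\|\phi\|_\infty$. So $\sum_p|c_{pq}|^2\le C\|\phi\|_\infty^2$, and the same holds with $p$ and $q$ exchanged. Summing first over the larger momentum, we see that the positive and negative parts of $\mathcal R$ contribute to $\la G\phi,\mathcal RG\phi\ra$ at most
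\[
C\tau\ell^4J^{-1}\|\phi\|_\infty^2\le C\ell^2\|\phi\|_\infty^2\qquad\text{and}\qquad C\ell^2J\|\phi\|_\infty^2
\]
in absolute value, respectively. On $P\mathfrak h\otimes P\mathfrak h$ we have $\|\phi\|_\infty^2\le CJ^6\ell^{-6}\|\phi\|_2^2$. This proves the norm bound in \eqref{Dbounds}.

For $\phi=1$ we keep only those negative terms in which both momenta equal the same $k\in\cP_+$. By \eqref{contact}, $c_{kk}=g+O(RJ/\ell)$. Hence
\[
\ell^6\cD^0_\ab\le C\ell^2\log\ell-\sum_{k\in\cP_+}\frac{c_{kk}^2}{\kappa_\ab k^2+\ell^{-2}}\le C\ell^2\log\ell-\sum_{k\in\cP_+}\frac{g_\ab^2}{\kappa_\ab k^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{eff}]
The kinetic energy is $T+\mathrm d\Gamma(t')+\tau n_H$, and $\nu\cdot\bN\le\nu\cdot\bn+3\mu n_H$. Insert the three lemmas in \eqref{split}. For $A'$ large, $\tau n_H$ absorbs all the multiples of $n_H$. It remains to note that
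\[
\tfrac12\la\Theta,(G+\cD)\Theta\ra=\la V[G]+V[\cD]\ra_\Phi,\qquad\chi V+V\chi-\chi V\chi=V-\chi_3V\chi_3 .\qedhere
\]
\end{proof}

\section{Localization and the Bogoliubov Hamiltonian}\label{sec:bog}

In this section we prove Proposition \ref{effbound}. The operator $H_{\rm eff}$ acts only on the low modes and commutes with $\bn$. We therefore fix $\bn$, and put $\sigma=\bn/\ell^3$ and $B=B(\sigma)$. Thus $|\sigma|\le C\mu$.

\begin{lemma}\label{small}
If $\cD$ is self-adjoint on $P\mathfrak h\otimes P\mathfrak h$ and $\|\cD\|\le CRJ^7\ell^{-4}$, then
\[
\pm\Big(V[\cD]-\frac12\sum_{\alpha,\beta}\cD^0_\ab n_\alpha n_\beta\Big)\le\frac TJ+\ell^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ project both particles onto $k=0$. For $0<s\le1$,
\[
\pm(\cD-\Pi\cD\Pi)\le\|\cD\|\big(s\Pi+2s^{-1}(1-\Pi)\big).
\]
We have $V[\Pi]\le\bar N^2$ and $V[1-\Pi]\le\bar Nn_+$. Moreover $V[\Pi\cD\Pi]$ differs from $\frac12\sum\cD^0_\ab n_\alpha n_\beta$ by at most $C\|\cD\|\bar N(n_++1)$. With $s=\ell^{-1/2}$ the total error is at most $CRJ^7K^4\ell^{-5/2}(n_++1)$. This suffices by \eqref{scales}.
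\end{proof}

Let $V_\delta=V[g\delta]$ be the contact interaction of the low modes. By \eqref{contact}, the compression of $G-g\delta$ has norm at most $CRJ^7\ell^{-4}$, and its condensate elements are $O(R\ell^{-4})$. We apply Lemma \ref{small} to this operator and to the operator of Proposition \ref{eff}. Since $\bar N^2\ell^{-4}(R+\log\ell)\le C\cE$, we get
\begin{equation}\label{replace}
V[G]\ge V_\delta-\frac TJ-C\cE,\qquad-V[\cD]\ge\mathcal C-\frac TJ-C\cE,\qquad\mathcal C:=\sum_{k\in\cP_+}\mathsf c(k,B)\ge0,
\end{equation}
with $\mathsf c$ defined in \eqref{f}.

Next we localize in $T$. The Fourier representation of $\chi_j$ gives $\|[\chi_j,X]\|\le CT_1^{-1}\|[T,X]\|$ for every operator $X$. The compression of $G$ has norm at most $Cp_c^3$, and each commutator with $T$ costs a factor $Cp_c^2$. Therefore
\[
\Big\|V[G]-\sum_j\chi_jV[G]\chi_j\Big\|=\frac12\Big\|\sum_j[\chi_j,[\chi_j,V[G]]]\Big\|\le CT_1^{-2}\bar N^2p_c^7\le C\cE .
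\]
We have $\chi^2T^2/(4T_*)\le T/4$. On the range of $\chi_1$ we have $\chi=1$ and $T^2/(4T_*)\le T/J$. With \eqref{replace} we arrive at
\begin{align}
H_{\rm eff}+\nu\cdot\bn+C\cE\ge{}&\chi_1\big((1-4/J)T+V_\delta+\mathcal C\big)\chi_1\notag\\
&+\chi_2\big(T/2+V_\delta\big)\chi_2+\chi_3(T/2)\chi_3 .\label{three}
\end{align}
We show that on the range of $\chi_j$ the $j$-th bracket is at least $\nu\cdot\bn+\ell^3\Omega-C\cE$. We use $q(\sigma)=E_{\rm main}(\sigma)-\nu\cdot\sigma$ and its minimum $q_*$. By \eqref{qstar}, $\Omega\le0$ and $\ell^3(\Omega-q_*)\le CK^5\ell^{-2}$.

\paragraph{The range of $\chi_3$.} Here $T/2\ge T_*/4=3\mu\bar N\ge\nu\cdot\bn$, which suffices.

\paragraph{The range of $\chi_2$.} At a fixed point $x$ of $\Lambda$, the densities $\varrho_\alpha(x)=\psi^*_{x\alpha}\psi_{x\alpha}$ are non-negative commuting operators. Hence $q(\varrho(x))\ge q_*$. Undoing the normal ordering, we get
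\[
V_\delta-\nu\cdot\bn\ge\int_\Lambda q(\varrho(x))\dd x-Cp_c^3\bar N\ge\ell^3\Omega-CJ^3K^2\ell^{-2}.
\]
The error is dominated by $T/2\ge T_1/4$.

\paragraph{The range of $\chi_1$.} Here $n_+\le CJ^4\ell^{1/2}$. For $k\in\cP_+$ put $d_{k\alpha}=n_\alpha^{-1/2}a_{0\alpha}^*a_{k\alpha}$, or $d_{k\alpha}=0$ if $n_\alpha=0$. Operators of different species commute, and
\[
d_{k\alpha}^*d_{k\alpha}\le a_{k\alpha}^*a_{k\alpha},\qquad[d_{k\alpha},d_{k\alpha}^*]\le1 .
\]
Define $\cK_k[B]=d_k^*\cdot Bd_k+\frac12(d_k\cdot Bd_k+\text{h.c.})$. For every real symmetric $B'$,
\begin{equation}\label{crude}
\pm\sum_{k\in\cP_+}\cK_k[B']\le C\|B'\|(n_++J^3).
\end{equation}

Insert $\psi=z+\phi$ in $V_\delta$. The terms linear in $\phi$ vanish. The terms of degrees zero and two add up to
\[
\ell^3E_{\rm main}(\sigma)+\sum_{k\in\cP_+}\cK_k[B]+O\big(\ell^{-3}(\bar N+n_+^2)\big).
\]
The quartic term is non-negative. By Cauchy--Schwarz, the expectation of the cubic term is at most
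\[
C\big(\mu\la n_+\ra\big)^{1/2}\big(p_c^3\la n_+^2\ra\big)^{1/2}\le CKJ^{7/2}\ell^{-1/4}\la T\ra\le\la T\ra/J
\]
in absolute value. Also $\ell^{-3}n_+^2\le CJ^4\ell^{-1/2}T$ and $\ell^{-3}\bar N\le C\cE$. It remains to show that
\begin{equation}\label{last}
\ell^3q(\sigma)+(1-6/J)T+\sum_{k\in\cP_+}\cK_k[B]+\mathcal C\ge\ell^3\Omega-C\cE .
\end{equation}

If $\ell^3(q(\sigma)-q_*)\ge C'\mu J^4\ell^{1/2}$ with $C'$ large, then \eqref{last} follows from \eqref{crude}. Otherwise $q(\sigma)-q_*\le CK^{30}\ell^{-1/2}\mu^2$, and Lemma \ref{near} gives
\[
\|B_-\|\le C\mu K^{10}\ell^{-1/6}\le J^{-3}\ell^{-2}.
\]
By \eqref{crude}, we may then replace $B$ by $B_+$ in $\cK_k$ at a cost $T/J+C\ell^{-2}$. Put $\theta=1-7/J$. Lemma \ref{bog}, applied with $\sqrt\theta\,k$ in place of $k$, gives
\[
\theta T+\sum_{k\in\cP_+}\cK_k[B_+]\ge\sum_{k\in\cP_+}\Big(f(\sqrt\theta\,k,B_+)-\theta^{-1}\mathsf c(k,B_+)\Big).
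\]
The sum of the last terms cancels $\mathcal C$ up to $C(\mu^2/J+\mu\|B_-\|)\ell^2J\le C\cE$.

By Lemma \ref{integral}, $f(\cdot,B_+)$ is non-negative and radially non-increasing. So $f(\sqrt\theta\,k,B_+)$ dominates its average over the cell $k+[0,\pi/\ell)^3$. These cells cover the part of the positive octant where $2\pi/\ell\le|k|\le p_c$. Therefore
\[
\sum_{k\in\cP_+}f(\sqrt\theta\,k,B_+)\ge\ell^3I(B_+)-C\ell^3\big(\mu^2\ell^{-1}+\mu^3p_c^{-1}\big)\ge\ell^3I(B)-C\cE .
\]
Since $q(\sigma)+I(B)=F(\sigma)-\nu\cdot\sigma\ge\Omega$, this proves \eqref{last}. Proposition \ref{effbound} and Theorem \ref{box} follow.\qed

\appendix

\section{The Bogoliubov Hamiltonian and its integral}

Let $k\ne0$ and $\eps=k^2\diag(\kappa_\alpha)$. For real symmetric $B$ with $\eps+2B>0$ put
\begin{equation}\label{ES}
\mathsf E=\big(\eps^{1/2}(\eps+2B)\eps^{1/2}\big)^{1/2},\qquad S=\eps^{-1/2}\,\mathsf E\,\eps^{-1/2}.
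\end{equation}
Then $S\eps S=\eps+2B$. Further put
\begin{equation}\label{f}
\mathsf c(k,B)=\frac12\sum_{\alpha,\beta}\frac{B_\ab^2}{\kappa_\ab k^2},\qquad f(k,B)=\frac12\Tr(\mathsf E-\eps-B)+\mathsf c(k,B).
\end{equation}
The definition of $\mathsf c$ makes sense for every $B$. The next lemma is a matrix version of the simple Bogoliubov bound in \cite{LS}.

\begin{lemma}\label{bog}
Let $B\ge0$. Let $d_1,\dots,d_M$ be commuting operators with $[d_\alpha,d_\beta^*]=\delta_\ab c_\alpha$, where $c_\alpha\le1$. Then
\[
d^*\cdot(\eps+B)d+\tfrac12(d\cdot Bd+\mathrm{h.c.})\ge f(k,B)-\mathsf c(k,B).
\]
\end{lemma}

\begin{proof}
With $x=(d+d^*)/\sqrt2$ and $y=(d-d^*)/(i\sqrt2)$, the left side equals
\[
\tfrac12(y-iSx)^*\cdot\eps\,(y-iSx)+\tfrac12\sum_\alpha(\mathsf E-\eps-B)_{\alpha\alpha}c_\alpha .
\]
The first term is non-negative. In the second, $\mathsf E_{\alpha\alpha}\le(\mathsf E^2)_{\alpha\alpha}^{1/2}\le(\eps+B)_{\alpha\alpha}$. So we may replace $c_\alpha$ by $1$.
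\end{proof}

\begin{lemma}\label{integral}
Let $h(x)=\log(1+x)-x+x^2/2$. For real symmetric $B$ define
\[
f_+(k,B)=\frac{k^2}{2\pi}\int_0^\infty\Tr h\big(k^{-2}(D_sBD_s)_+\big)\dd s .
\]
Then $f\le f_+$, with equality if $B\ge0$. The function $f_+$ is non-decreasing in $B$ and non-increasing in $|k|$. Moreover
\[
0\le f_+\le C\min\Big(\frac{\|B\|^2}{k^2},\frac{\|B\|^3}{k^4}\Big),\qquad\int_{\R^3}f_+(k,B)\frac{\dd k}{(2\pi)^3}=I(B).
\]
The function $I$ is non-decreasing, and
\begin{equation}\label{lip}
|I(B)-I(B')|\le C(\|B\|+\|B'\|)^{3/2}\|B-B'\| .
\end{equation}
\end{lemma}

\begin{proof}
We use the standard formula
\[
\Tr(\mathsf E-\eps)=\frac1\pi\int_0^\infty\log\frac{\det(\mathsf E^2+u^2)}{\det(\eps^2+u^2)}\dd u .
\]
For $u=k^2s$ the quotient equals $\det(1+k^{-2}D_sBD_s)$. Elementary integrals give
\[
\int_0^\infty(D_s^2)_{\alpha\alpha}\dd s=\pi,\qquad\int_0^\infty(D_s^2)_{\alpha\alpha}(D_s^2)_{\beta\beta}\dd s=\frac{2\pi}{\kappa_\ab}.
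\]
Hence $f=\frac{k^2}{2\pi}\int_0^\infty\Tr h(k^{-2}D_sBD_s)\dd s$.

Now $h(0)=0$ and $h'(x)=x^2/(1+x)$. So $h\le0$ on $(-1,0]$. On $[0,\infty)$ the function $h$ is increasing, convex and at most $\min(x^2,x^3)$. Together with the min-max principle, this gives the monotonicity statements and the bounds, including \eqref{lip}. Finally, for $x\ge0$ an integration by parts gives
\[
\int_{\R^3}k^2h(x/k^2)\frac{\dd k}{(2\pi)^3}=\frac{x^{5/2}}{5\pi^2}\int_0^\infty\frac{\dd k}{1+k^2}=\frac{x^{5/2}}{10\pi}.\qedhere
\]
\end{proof}

\section{The energy functional and its convex envelope}\label{app:conv}

Let $\bar a=1$, let $\mu$ be small, and let $\nu_\alpha\le3\mu$. Put $q(\sigma)=E_{\rm main}(\sigma)-\nu\cdot\sigma$ and $q_*=\min_{\sigma\ge0}q(\sigma)$. Since $g_\ab\ge0$ and $g_{\alpha\alpha}\ge c$, we have $q(\sigma)\ge c|\sigma|^2-3\mu|\sigma|$. Also $0\le E_{\rm LHY}(\sigma)\le C|\sigma|^{5/2}$. Thus the minimizers of $q$ and of $q+E_{\rm LHY}$ satisfy
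\begin{equation}\label{qstar}
|\sigma|\le C\mu,\qquad\text{and}\qquad-C\mu^2\le q_*\le\Omega(\nu)\le\min(0,\ q_*+C\mu^{5/2}).
\end{equation}

The next lemma replaces the miscibility condition: densities that nearly minimize $q$ are nearly stable.

\begin{lemma}\label{near}
If $|\sigma|\le C\mu$ and $q(\sigma)\le q_*+\delta\mu^2$ with $0<\delta\le1$, then $B(\sigma)\ge-C\delta^{1/3}\mu$.
\end{lemma}

\begin{proof}
Let $x$ be a unit vector and $s=\delta^{2/3}\mu$. Let $x'$ be obtained from $x$ by setting to zero the components with $\sigma_\alpha<s$. Then
\[
|x\cdot B(\sigma)x-x'\cdot B(\sigma)x'|\le C\sqrt{s\mu}.
\]
The vector $y_\alpha=\sqrt{s\sigma_\alpha}\,x'_\alpha$ satisfies $\sigma\pm y\ge0$. Hence
\[
s\,x'\cdot B(\sigma)x'=q(\sigma+y)+q(\sigma-y)-2q(\sigma)\ge-2\delta\mu^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{env}
Let all $\rho_\alpha$ be positive and $|\rho|$ small. With $\mu=C|\rho|$ for a suitable $C$, there is $\nu$ with $\nu_\alpha\le\mu$ and $F^{**}(\rho)=\nu\cdot\rho+\Omega(\nu)$. There is also a finite convex combination $\rho=\sum\lambda_j\sigma^j$ such that
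\[
F^{**}(\rho)=\sum\lambda_jF(\sigma^j),\qquad|\sigma^j|\le C\mu,\qquad B(\sigma^j)\ge-C\mu^{7/6}.
\]
\end{lemma}

\begin{proof}
The function $F$ is continuous and superlinear. So $F^{**}(\rho)$ is attained by a finite convex combination with $\lambda_j>0$. Let $\nu$ be a subgradient of $F^{**}$ at $\rho$. Then
\[
\nu_\alpha|\rho|\le F^{**}(\rho+|\rho|e_\alpha)\le C|\rho|^2 .
\]
Moreover $F(\sigma)-\nu\cdot\sigma\ge F^{**}(\rho)-\nu\cdot\rho$ for all $\sigma$. Averaging shows that equality holds at every $\sigma^j$. By \eqref{qstar}, $|\sigma^j|\le C\mu$ and $q(\sigma^j)\le q_*+C\mu^{5/2}$. Now apply Lemma \ref{near}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) If $g=(g_\ab)\ge0$, then $E_{\rm main}$ is convex. The matrix $D_sB(\rho)D_s$ has the same eigenvalues as $g^{1/2}\diag(\rho)D_s^2\,g^{1/2}$, which is non-negative and linear in $\rho$. As $X\mapsto\Tr X^{5/2}$ is convex on non-negative matrices, $E_{\rm LHY}$ is convex too. If all $\kappa_\alpha$ equal $\kappa$, then
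\[
I(B)=\frac{2\sqrt2}{15\pi^2}\kappa^{-3/2}\Tr B_+^{5/2},
\]
which gives the stated formula.

(ii) Here constants depend on the potentials. Put $x_\alpha=\sqrt{g_{\alpha\alpha}}\,\sigma_\alpha$ and
\[
s=x_1+x_2,\qquad y=\frac{2\sqrt2}{15\pi^2}\sum_\alpha\kappa_\alpha^{-3/2}g_{\alpha\alpha}^{5/4}x_\alpha,\qquad F_0=\frac{s^2}2+ys^{3/2}.
\]
The function $F_0$ agrees with $F$ on the two axes and is affine on each segment where $s$ is constant. So $F^{**}\le F_0$.

Conversely, $E_{\rm main}=s^2/2+cx_1x_2$ with $c>0$. Comparing with the nearer axis by means of \eqref{lip} gives
\[
F-F_0\ge cx_1x_2-Cs^{3/2}\sqrt{x_1x_2}\ge-Cs^3 .
\]
Let $s_0,y_0$ be the values at $\sigma=\rho$. For $|\sigma|\le C|\rho|$, the difference between $F_0$ and its tangent plane at $\rho$ is at least
\[
\tfrac12(s-s_0)^2+(y-y_0)(s^{3/2}-s_0^{3/2})\ge-C|\rho|^3 .
\]
Averaging over the $\sigma^j$ of Lemma \ref{env} gives $F^{**}(\rho)\ge F_0(\rho)-C|\rho|^3$.
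\end{proof}

\section{Slowly decaying potentials}

\begin{proof}[Proof of Proposition \ref{counter}]
Constants may depend on $\delta$. All $g_\ab$ equal $8\pi a$. So $E_{\rm main}=4\pi a|\rho|^2$ is a convex minorant of $F$, which proves the second claim.

Apply Theorem \ref{comp} with $b=n^{-1/3}$, $r=b/2$ and $a(w_\ab)=(1+Cn^{1/3})a$, taking $w_{11}=w_{22}$. Since $w$ vanishes for $|x|<r$, \eqref{scat} gives $\widehat w_\ab(0)=8\pi a+O(n^{1/3})$.

Let $k\in\R^3$ with $0<|k|\le1/b$. Put all particles of species $1$ in the orbital $\cos(k\cdot x)$ and all particles of species $2$ in $\sin(k\cdot x)$. Both orbitals are cut off near the boundary of the box and normalized. As $L\to\infty$, the energy per volume of this product state tends to
\[
nk^2+\frac{n^2}8\Big(2\widehat w_{11}(0)+2\widehat w_{12}(0)+\widehat w_{11}(2k)-\widehat w_{12}(2k)\Big).
\]
The potential $w_{12}$ is supported in $\{|x|\le b\}$, so $\widehat w_{12}(2k)\ge\widehat w_{12}(0)-Cb^2k^2$. On the other hand,
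\[
\widehat w_{11}(0)-\widehat w_{11}(2k)\ge\int_{|x|>1/|k|}v_{11}(x)\big(1-\cos(2k\cdot x)\big)\dd x\ge c|k|^\delta .
\]
Therefore
\[
e(n/2,n/2)\le4\pi an^2+Cnk^2-cn^2|k|^\delta+Cn^{7/3}.
\]
Choose $|k|$ to be a small multiple of $n^{1/(2-\delta)}$. The claim follows, because $\delta/(2-\delta)<\frac13$.
\end{proof}

\end{document}
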